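# Positivity and Asymptotics of Kronecker Coefficients for Ordinary and Spin Representations of Symmetric Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $w(\lambda)$ be the larger of the numbers of rows and columns of a Young diagram $\lambda$. We show that the Kronecker coefficient $g(\lambda,\mu,\nu)$ of $\mathfrak S_n$ is positive whenever $w(\lambda)w(\mu)w(\nu)\le cn^2$, where $c>0$ is an absolute constant. This condition is optimal up to the value of $c$. In the same range we obtain a convergent expansion of $\log g(\lambda,\mu,\nu)$, which gives an asymptotic formula for every triple of balanced diagrams. In particular, almost all Kronecker coefficients are positive. The results extend to spin representations, to any number of tensor factors and to plethysm coefficients. The proof uses a Jucys–Murphy element to find a zero-free region for Schur functions, and follows such regions through products of characters.

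## 1 Introduction

The irreducible decomposition of a large representation of a symmetric group defines an ensemble of Young diagrams. A limit shape theorem locates the bulk of this ensemble, but does not tell whether a prescribed diagram occurs, or how often. In this paper we answer these questions for tensor products.

Let $\mathcal P_n$, $\mathcal{SP}_n$ and $\mathcal{OP}_n$ be the sets of partitions of $n$ into arbitrary, distinct and odd parts respectively. The number of parts of $\lambda$ is $l(\lambda)$. We call
$$w(\lambda)=\max\{\lambda_1,\,l(\lambda)\}$$
the *width* of $\lambda\in\mathcal P_n$. It lies between $\sqrt n$ and $n$. Diagrams of width $O(\sqrt n)$ are said to be *balanced*.

Let $\widetilde{\mathfrak S}_n$ ($n\ge4$) be a Schur double cover of $\mathfrak S_n$. An irreducible representation $\xi$ of $\widetilde{\mathfrak S}_n$ is either ordinary, with a label in $\mathcal P_n$, or spin, with a label in $\mathcal{SP}_n$. Its character is denoted by $\chi^\xi$, and the width of its label by $w(\xi)$. Set
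$$g(\xi_1,\dots,\xi_q)=\dim(\xi_1\otimes\cdots\otimes\xi_q)^{\widetilde{\mathfrak S}_n}.$$
This number vanishes if the number of spin factors is odd. Otherwise
$$g(\xi_1,\dots,\xi_q)=\frac{\prod_i\dim\xi_i}{n!}\sum_{x\in\mathfrak S_n}\prod_{i=1}^q\frac{\chi^{\xi_i}(\tilde x)}{\dim\xi_i},\tag{1.1}$$
where $\tilde x$ is either lift of $x$. For three ordinary representations we get the Kronecker coefficient $g(\lambda,\mu,\nu)$, the multiplicity of $\nu$ in $\lambda\otimes\mu$.

Biane [Bia98] showed that the tensor product of two balanced representations concentrates at the limit shape of the Plancherel measure. In [Bia01] he explained such concentration by approximate factorization of characters. Hora [Hor23] used this property to find the time evolution of limit shapes under the restriction-induction (Res-Ind) chain on spin representations. One step of this chain is tensoring with the permutation representation. He also raised problems on the characters of uniformly random partitions and strict partitions.

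Much less is known about individual multiplicities. Deciding whether $g(\lambda,\mu,\nu)>0$ is NP-hard [IMW17]. Positivity has been shown for various special families, for example in [BeBe04], [IkPa17], [LuSe17] and [HaRy23]. An irreducible representation whose tensor square contains all the irreducible ones is obtained for $n\ne2,4,9$ in [OAI26]. Products of sufficiently many factors are treated in [LST21] and [Sel24]. For the largest coefficients and diagrams of large dimension, see [PPY19] and [Slo26].

Pak and Panova conjectured that almost all Kronecker coefficients are positive, and that $g(\lambda,\lambda,\lambda)=\sqrt{n!}\,e^{-O(n)}$ for squares and staircases ([PaPa20], [PaPa23]). As far as we know, even positivity has been open for general balanced triples.

The aim of this paper is to evaluate (1.1) in the largest range that can be described by the product of the widths. The difficulty is cancellation. For balanced diagrams the sum in (1.1) can be as small as $e^{-c\sqrt n}$ (see (5.1)), although the identity alone contributes $1$. Bounds on absolute values of characters therefore cannot suffice. We study complex zeros instead.

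Regard the Schur function $s_\lambda$ as a polynomial in the power sums $p_1,\dots,p_n$, and write $s_\lambda(a)$ for its value at $p_k=a_k$.

**Theorem 1.1.** *Let $\lambda\in\mathcal P_n$, $n\ge1$. If $a\in\mathbb C^n$ satisfies*
$$|a_1|\ge 8w(\lambda)+|a_2|+\cdots+|a_n|,\tag{1.2}$$
*then $s_\lambda(a)\neq0$.* □

For $x\in\mathfrak S_n$, let $m_k(x)$ be the number of its $k$-cycles, and set $|x|=\sum_k(k-1)m_k(x)$.

**Definition 1.2.** For a central function $f$ on $\mathfrak S_n$ with $f(e)=1$, set
$$Z_f(t_2,\dots,t_n)=\sum_{x\in\mathfrak S_n}f(x)\prod_{k=2}^n t_k^{m_k(x)}.$$
The *zero-free radius* $r(f)$ is the supremum of those $r>0$ for which $Z_f$ has no zero in
$$\mathbb D(r)=\{t:\ |t_k|<r^{k-1}\text{ for }2\le k\le n\}.\qquad\square$$

The mixed Taylor coefficients of $\log Z_f$ are cumulants of the values of $f$ on disjoint cycles. A lower bound for $r(f)$ can thus be viewed as approximate factorization to all orders.

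To each $\xi$ we attach a real central function $f_\xi$ on $\mathfrak S_n$. If $\xi$ is ordinary, $f_\xi=\chi^\xi/\dim\xi$. If $\xi$ is spin and the type of $x$ belongs to $\mathcal{OP}_n$, then $f_\xi(x)$ is the value of $\chi^\xi/\dim\xi$ at the standard lift of $x$ (see §6.2). On the remaining classes we set $f_\xi=0$.

**Theorem 1.3.** *Let $n\ge4$.*

*(1) Every ordinary or spin irreducible representation $\xi$ satisfies*
$$r(f_\xi)\ge\frac1{48\,w(\xi)}.$$

*(2) Any central functions $f,f'$ on $\mathfrak S_n$ with $f(e)=f'(e)=1$ satisfy*
$$r(ff')\ge\frac n{64}\,r(f)\,r(f').\qquad\square$$

We come to the main theorem. Throughout the paper, $C=48\cdot64=3072$. Define $\kappa_j(f)$ by the formal expansion
$$\log\sum_{x\in\mathfrak S_n}f(x)z^{|x|}=\sum_{j\ge1}\kappa_j(f)z^j.$$
Only the values of $f$ on $|x|\le j$ enter $\kappa_j(f)$. Indicating a class by its nontrivial cycle lengths and writing $n^{\downarrow k}=n(n-1)\cdots(n-k+1)$, we have
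$$\kappa_1=\frac{n^{\downarrow2}}2f(2),\qquad \kappa_2=\frac{n^{\downarrow3}}3f(3)+\frac{n^{\downarrow4}}8f(2,2)-\frac{\kappa_1^2}2.\tag{1.3}$$

**Theorem 1.4.** *Let $\xi_1,\dots,\xi_q$ be irreducible representations of $\widetilde{\mathfrak S}_n$, an even number of which are spin. Assume*
$$\varepsilon:=n\prod_{i=1}^q\frac{C\,w(\xi_i)}n\le1.$$
*Then $g(\xi_1,\dots,\xi_q)>0$. Moreover, $f=f_{\xi_1}\cdots f_{\xi_q}$ satisfies $|\kappa_j(f)|\le n\varepsilon^j$ for all $j$, and*
$$\left|\,\log\frac{n!\;g(\xi_1,\dots,\xi_q)}{\prod_i\dim\xi_i}-\sum_{j=1}^{N-1}\kappa_j(f)\right|\le n\,\varepsilon^N\qquad(1\le N\le n).\tag{1.4}$$
□

**Corollary 1.5.** *Let $\lambda,\mu,\nu\in\mathcal P_n$.*

*(1) If $w(\lambda)w(\mu)w(\nu)\le n^2/C^3$, then $g(\lambda,\mu,\nu)>0$.*

*(2) If $w(\lambda)w(\mu)w(\nu)\le n^2/C^4$, then $\lambda\otimes\mu\otimes\nu$ contains every irreducible representation of $\mathfrak S_n$.*

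*(3) If $w(\lambda)w(\mu)w(\nu)=o(n^{5/3})$, then, with $f=f_\lambda f_\mu f_\nu$ in (1.3),*
$$g(\lambda,\mu,\nu)\sim\frac{\dim\lambda\,\dim\mu\,\dim\nu}{n!}\,e^{\kappa_1+\kappa_2}\qquad(n\to\infty).$$

*(4) There is $c>0$ such that the conclusions of (1) and (2) hold for all but a proportion $O(e^{-cn^{1/6}})$ of the triples in $\mathcal P_n^3$.*

*The four assertions remain true if two of the three representations are spin.* □

There are vanishing Kronecker coefficients with $w(\lambda)w(\mu)w(\nu)=(1+o(1))n^2$, so (1) and (2) are optimal up to the constants (§5.1). Assertions (3) and (4) prove the conjectures of Pak and Panova quoted above (see §5.2 for squares and staircases).

We have not optimized $C$, and the hypotheses can be met only for very large $n$. By (1), the product of two balanced representations contains every $\nu$ whose width is at most a small multiple of $n$. Wider $\nu$ are outside our range, so the result of [OAI26] does not follow from ours.

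The method also applies to plethysm $s_\lambda[s_\mu]$. Earlier positivity results such as those of [BIP19] concern $\nu$ with a very long first row.

**Theorem 1.6.** *Let $\lambda\in\mathcal P_a$, $\mu\in\mathcal P_b$ and $\nu\in\mathcal P_n$, where $n=ab\ge4$. If*
$$\varepsilon:=C^2\,w(\lambda)^{1/b}\,w(\mu)\,w(\nu)/n\le1,$$
*then*
$$\langle s_\lambda[s_\mu],s_\nu\rangle=\frac{\dim\lambda\,(\dim\mu)^a\dim\nu}{a!\,(b!)^a}\,e^{\theta}$$
*for a real number $\theta$ with $|\theta|\le n\varepsilon$. In particular, this coefficient is positive.* □

Let us indicate the origin of our tools. The operator in (2.1) is the Lax operator of Nazarov–Sklyanin [NaSk13], whose eigenvectors are studied in [MiMo23]. Moll [Mol23] combined it with coherent states to treat random partitions. The contraction of variables in §3 comes from the Lee–Yang theory of Asano [Asa70] and Ruelle [Rue71]; see also [Hin97]. Truncating the logarithm of a zero-free polynomial is the method developed in [Bar16].

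Theorem 1.1 is proved in §2 and Theorem 1.3 in §3. The results on multiplicities are deduced in §4. In §5 we discuss sharpness, balanced diagrams and the Res-Ind chain. The classical facts that we use are stated in the Appendix.

## 2 Jucys–Murphy element and zeros of Schur functions

Let $\Lambda=\mathbb C[p_1,p_2,\dots]$ carry the Hermitian inner product for which the Schur functions are orthonormal. The adjoint of multiplication by $p_k$ is $p_k^\perp=k\,\partial/\partial p_k$.

We shall show that a suitable translate of $s_\lambda$ is an approximate common eigenvector of the operators $p_k^\perp$. This will prevent it from vanishing at the point determined by the approximate eigenvalues.

Fix $\lambda\in\mathcal P_n$ and set $w=w(\lambda)$. Let $\mathcal F$ be the span of the $s_\nu$ such that $\nu$ fits in the $w\times w$ square, and let $P$ be the orthogonal projection onto $\mathcal F$. By the Murnaghan–Nakayama rule, each $p_k^\perp$ preserves $\mathcal F$.

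In this section $\mu$ runs over the diagrams formed by adding one box to $\lambda$. Let $c_\mu$ be the content of this box, and set
$$\mathfrak m_\mu=\frac{\dim\mu}{(n+1)\dim\lambda}.$$
These are the masses of Kerov's transition measure. We have $\sum_\mu\mathfrak m_\mu=1$ and $|c_\mu|\le w$.

**Lemma 2.1.** *For each $\mu$ there exist $\psi_0^\mu,\dots,\psi_n^\mu\in\mathcal F$ such that $\psi_0^\mu=s_\lambda$ and*
$$\sum_{k=1}^{n-i}p_k\psi^\mu_{i+k}+\sum_{k=1}^{i}p_k^\perp\psi^\mu_{i-k}=c_\mu\psi_i^\mu\qquad(0\le i\le n),\tag{2.1}$$
$$p_k^\perp s_\lambda=\sum_\mu\mathfrak m_\mu c_\mu\psi_k^\mu\qquad(1\le k\le n).\tag{2.2}$$
□

*Proof.* Define linear maps $\Theta_j:\mathbb C[\mathfrak S_{n+1}]\to\Lambda$ for $0\le j\le n$ as follows. If the cycle of $x$ through $n+1$ has length $j+1$ and the other cycles have type $\rho$, then $\Theta_j(x)=p_\rho$. Otherwise $\Theta_j(x)=0$.

Consider the Jucys–Murphy element $J=\sum_{l=1}^n(l\ \ n+1)$. Suppose the cycle of $x$ through $n+1$ has length $j+1$, and multiply $x$ by $(l\ \ n+1)$. As $l$ runs over this cycle, a cycle of length $k$ is cut off from it, once for each $k=1,\dots,j$. If $l$ lies in another cycle, the two cycles are joined, and each $k$-cycle offers $k$ such letters $l$. Hence
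$$\Theta_i(Ju)=\sum_{k=1}^{n-i}p_k\Theta_{i+k}(u)+\sum_{k=1}^ip_k^\perp\Theta_{i-k}(u),\qquad u\in\mathbb C[\mathfrak S_{n+1}].\tag{2.3}$$

Let $e_\nu$ denote the minimal central projection of $\mathbb C[\mathfrak S_{|\nu|}]$ associated with $\nu$. Recall that
$$e_\lambda=\sum_\mu e_\lambda e_\mu,\qquad Je_\lambda e_\mu=c_\mu e_\lambda e_\mu.$$
Set
$$\psi_j^\mu=\frac{\Theta_j(e_\lambda e_\mu)}{\mathfrak m_\mu\dim\lambda}.$$
Then (2.1) follows from (2.3). By the branching rule, the part of $e_\lambda e_\mu$ supported on $\mathfrak S_n$ is $\mathfrak m_\mu e_\lambda$. Since $\Theta_0(e_\lambda)=(\dim\lambda)s_\lambda$, we get $\psi_0^\mu=s_\lambda$. Taking $u=e_\lambda$ in (2.3) gives (2.2).

It remains to show $\psi_j^\mu\in\mathcal F$. The coefficient of $x$ in $e_\lambda e_\mu$ is a constant multiple of $\chi^\mu(e_\lambda x^{-1})$, and is invariant under conjugation by $\mathfrak S_n$. Fix a full cycle $\gamma$ on $\{n-j+1,\dots,n+1\}$. Then $\psi_j^\mu$ is a multiple of
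$$\sum_{x\in\mathfrak S_{n-j}}\chi^\mu(e_\lambda\gamma^{-1}x^{-1})\,p_{\operatorname{type}x}.$$
By (6.1), the coefficient of $s_\nu$ in this sum is a multiple of
$$\chi^\mu(e_\lambda\gamma^{-1}e_\nu)=\chi^\mu(e_\nu e_\lambda\gamma^{-1}).$$
This vanishes unless $\nu\subset\lambda$. ■

Define an operator $L$ on the orthogonal sum $\mathcal F^{n+1}$ by
$$(LF)_i=\sum_{k=1}^{n-i}Pp_kF_{i+k}+\sum_{k=1}^ip_k^\perp F_{i-k}\qquad(0\le i\le n).$$

**Lemma 2.2.** *We have $\|L\|\le w$.* □

*Proof.* The matrix of $L$ is a finite section of the block Laurent matrix with symbol
$$S(\zeta)=\sum_{k=1}^{2w-1}\bigl(\zeta^{-k}Pp_k+\zeta^kp_k^\perp\bigr)\big|_{\mathcal F},\qquad|\zeta|=1.$$
It therefore suffices to show $\|S(\zeta)\|\le w$.

Take an orthonormal basis $v_0,\dots,v_{2w-1}$ of $\mathbb C^{2w}$. Identify $\mathcal F$ unitarily with $\bigwedge^w\mathbb C^{2w}$ by
$$s_\nu\longleftrightarrow v_{\nu_1+w-1}\wedge v_{\nu_2+w-2}\wedge\cdots\wedge v_{\nu_w}.$$
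By the Murnaghan–Nakayama rule, $Pp_k$ is the derivation induced by the shift $v_i\mapsto v_{i+k}$, where $v_i=0$ for $i\ge2w$. Its adjoint $p_k^\perp|_{\mathcal F}$ is induced by the opposite shift. Both vanish for $k\ge 2w$.

Hence $S(\zeta)$ is the derivation induced by the Hermitian matrix $(\zeta^{j-i})_{i,j}-I$. The first term has rank one, so the eigenvalues are $2w-1$ with multiplicity one and $-1$ otherwise. An eigenvalue of $S(\zeta)$ is a sum of $w$ of these eigenvalues, and thus equals $w$ or $-w$. ■

**Lemma 2.3.** *Let $y\in\mathbb C^n$. If $h\in\mathbb C[p_1,\dots,p_n]$ vanishes at $p=\bar y$, then*
$$\sum_{k=1}^n\|(p_k^\perp-y_k)h\|^2\ge\|h\|^2.\qquad\square$$

*Proof.* The $p_\rho$ are orthogonal, with $\|p_\rho\|^2=z_\rho$ (see §6.1). Hence the norm on $\mathbb C[p_1,\dots,p_n]$ is the $L^2$ norm for the Gaussian density $\prod_k(\pi k)^{-1}e^{-|p_k|^2/k}$ on $\mathbb C^n$. We use this norm for entire functions also. If $F=\sum_\rho F_\rho p_\rho$ is entire and $F(0)=0$, then
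$$\sum_{k=1}^n\|p_k^\perp F\|^2=\sum_\rho|\rho|\,|F_\rho|^2z_\rho\ge\|F\|^2.\tag{2.4}$$

Set
$$(Uh)(p)=h(p+\bar y)\exp\Bigl(-\sum_{k=1}^n\frac{y_kp_k}k-\sum_{k=1}^n\frac{|y_k|^2}{2k}\Bigr).$$
A translation in the Gaussian integral shows that $U$ is isometric. Differentiation gives $p_k^\perp U=U(p_k^\perp-y_k)$. Apply (2.4) to $F=Uh$. ■

We choose $y$ by solving a scalar version of (2.1) and (2.2).

**Lemma 2.4.** *Under (1.2), there exist complex numbers $\phi_j^\mu$ $(0\le j\le n)$ and $y_k$ $(1\le k\le n)$ such that*
$$\sum_{k=1}^{n-i}a_k\phi^\mu_{i+k}+\sum_{k=1}^iy_k\phi^\mu_{i-k}=c_\mu\phi_i^\mu\qquad(0\le i\le n-1),\tag{2.5}$$
$$y_k=\sum_\mu\mathfrak m_\mu c_\mu\phi_k^\mu,\tag{2.6}$$
$$\phi_0^\mu=1,\qquad\sum_{j=1}^n2^j|\phi_j^\mu|\le1.\tag{2.7}$$
□

*Proof.* The arrays $\phi$ satisfying (2.7) form a compact convex set. For such an array define $y$ by (2.6), so that $\sum_k2^k|y_k|\le w$. Define a new array by $\hat\phi_0^\mu=1$ and
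$$a_1\hat\phi^\mu_{i+1}=c_\mu\phi_i^\mu-\sum_{k=2}^{n-i}a_k\phi^\mu_{i+k}-\sum_{k=1}^iy_k\phi^\mu_{i-k}\qquad(0\le i\le n-1).$$
Take absolute values, multiply by $2^{i+1}$ and sum over $i$. We get
$$|a_1|\sum_{j=1}^n2^j|\hat\phi_j^\mu|\le4w+\frac12\sum_{k=2}^n|a_k|+4w\le|a_1|.$$
Thus the continuous map $\phi\mapsto\hat\phi$ preserves our set. Brouwer's theorem gives a fixed point, which satisfies (2.5). ■

*Proof of Theorem 1.1.*

*Step 1.* Take $\phi$ and $y$ from Lemma 2.4. By (2.6) and (2.7),
$$\sum_{j=0}^n|\phi_j^\mu|\le\frac32,\qquad\sum_{j=0}^nj|\phi_j^\mu|\le\frac12,\qquad\sum_{k=1}^n|y_k|\le\frac w2.\tag{2.8}$$
Let $T$ be the substitution $p_k\mapsto p_k+a_k-\bar y_k$ $(1\le k\le n)$. Since
$$T=\exp\sum_{k=1}^n\frac{a_k-\bar y_k}{k}\,p_k^\perp,$$
it preserves $\mathcal F$ and commutes with every $p_k^\perp$. Set
$$h=Ts_\lambda,\qquad b_k=p_k^\perp-y_k,\qquad\beta=\Bigl(\sum_{k=1}^n\|b_kh\|^2\Bigr)^{1/2}.$$
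We have $h\ne0$ and $h(\bar y)=s_\lambda(a)$. By Lemma 2.3, it is enough to show $\beta<\|h\|$.

Define $E^\mu\in\mathcal F^{n+1}$ by $E_j^\mu=T\psi_j^\mu-\phi_j^\mu h$. Note that $E_0^\mu=0$. Equations (2.2) and (2.6) give $b_kh=\sum_\mu\mathfrak m_\mu c_\mu E_k^\mu$, and hence
$$\beta\le w\max_\mu\|E^\mu\|.\tag{2.9}$$

*Step 2.* Fix $\mu$ and omit it from the superscripts. Define $M:\mathcal F^{n+1}\to\mathcal F^n$ by
$$(MF)_i=\sum_{k=1}^{n-i}(a_k-\bar y_k)F_{i+k}+(LF)_i-c_\mu F_i\qquad(0\le i\le n-1).$$
Since $E_0=0$, the term of $ME$ containing $a_1$ has norm exactly $|a_1|\,\|E\|$. Estimating the other terms by Lemma 2.2 and using (1.2) and (2.8), we obtain
$$\|ME\|\ge\Bigl(|a_1|-\sum_{k\ge2}|a_k|-\sum_k|y_k|-2w\Bigr)\|E\|\ge5w\|E\|.\tag{2.10}$$

*Step 3.* Applying $PT$ to (2.1), we see that $M$ annihilates $(T\psi_j)_j$. Together with (2.5), this yields
$$-(ME)_i=\sum_{k=1}^{n-i}\phi_{i+k}\,Pb_k^*h+\sum_{k=1}^i\phi_{i-k}\,b_kh,\tag{2.11}$$
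where $b_k^*=p_k-\bar y_k$. The relation $[b_k,b_k^*]=k$ gives
$$\|b_k^*h\|^2=\|b_kh\|^2+k\|h\|^2.$$
For fixed $j$, the terms of (2.11) containing $\phi_j$ belong to different components $i$. Therefore
$$\begin{aligned}\|ME\|&\le\sum_{j=0}^n|\phi_j|\Bigl(\sum_{k=1}^j\|b_k^*h\|^2+\beta^2\Bigr)^{1/2}\\&\le\sum_{j=0}^n|\phi_j|\bigl(\sqrt2\,\beta+j\|h\|\bigr)\le3\beta+\frac12\|h\|.\end{aligned}\tag{2.12}$$
Combining (2.9), (2.10) and (2.12), we get $5\beta\le3\beta+\frac12\|h\|$. Thus $\beta\le\frac14\|h\|$. ■

## 3 Proof for zero-free radius

*Proof of Theorem 1.3 (1).* Let $\lambda$ be any nonempty partition and $w=w(\lambda)$. Suppose $|t_k|\le(48w)^{1-k}$ for $k\ge2$. The numbers $a_1=16w$ and $a_k=(16w)^kt_k$ satisfy
$$\sum_{k\ge2}|a_k|\le16w\sum_{k\ge2}3^{1-k}=8w.$$
Theorem 1.1 and homogeneity of $s_\lambda$ give
$$s_\lambda(1,t_2,t_3,\dots)\ne0\qquad\text{if }\ |t_k|\le(48w(\lambda))^{1-k}\ \text{ for all }k\ge2.\tag{3.1}$$
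By (6.1), $Z_{f_\lambda}(t)=\frac{n!}{\dim\lambda}s_\lambda(1,t_2,\dots,t_n)$. This settles the ordinary case.

Let $\xi$ be spin with label $\lambda$. By (6.2) and (6.3), $Z_{f_\xi}(t)$ is a nonzero constant times the value of $Q_\lambda$ at $p_1=1$, $p_k=2^{(k-1)/2}t_k$. By (6.4) and homogeneity, its square is a nonzero constant times $s_{D(\lambda)}(1,t_2',t_3',\dots)$, where
$$t_k'=\begin{cases}2^{-(k-1)/2}t_k,&k\le n,\ k\text{ odd},\\0,&\text{otherwise}.\end{cases}$$
We have $w(D(\lambda))=\lambda_1+1$ and $w(\xi)=\lambda_1$. Also $\lambda_1\ge3$, because $n\ge4$. Thus (3.1) gives
$$r(f_\xi)\ge\frac{\sqrt2}{48(\lambda_1+1)}\ge\frac1{48\lambda_1}.\qquad\blacksquare$$

For products we need two classical lemmas, whose short proofs we include.

**Lemma 3.1.** *(1) Suppose $H(u,v)=\sum_{i,j=0}^dH_{ij}u^iv^j$ has no zero for $|u|<\alpha$, $|v|<\beta$. Then*
$$\sum_{i=0}^d\binom di^{-1}H_{ii}z^i\ne0\qquad(|z|<\alpha\beta).$$

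*(2) Suppose $\sum_{i=0}^dc_iz^i$ has no zero for $|z|<\alpha$, and $\sum_{i=0}^d\binom di\gamma_iz^i$ has no zero for $|z|<\beta$. Then $\sum_{i=0}^d\gamma_ic_iz^i$ has no zero for $|z|<\alpha\beta$.* □

*Proof.* First let $d=1$. The polynomial $H(\alpha z,\beta z)$ has degree at most two and no zero in the open unit disc. Hence $H_{00}\ne0$ and $\alpha\beta|H_{11}|\le|H_{00}|$. This proves (1) for $d=1$, which is the Asano contraction.

For general $d$, let $\sigma_i$ be the elementary symmetric polynomials and consider
$$\sum_{i,j}H_{ij}\binom di^{-1}\binom dj^{-1}\sigma_i(u_1,\dots,u_d)\,\sigma_j(v_1,\dots,v_d).$$
Two applications of the Grace–Walsh–Szegő theorem (§6.3) show that it has no zero when all $|u_l|<\alpha$ and all $|v_l|<\beta$. Apply the case $d=1$ to each pair $(u_l,v_l)$ in turn. The resulting polynomial
$$\sum_iH_{ii}\binom di^{-2}\sigma_i(z_1,\dots,z_d)$$
has no zero when all $|z_l|<\alpha\beta$. Setting $z_1=\dots=z_d=z$ gives (1).

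Assertion (2) is the case in which $H$ is a product of a polynomial in $u$ and a polynomial in $v$. ■

**Lemma 3.2.** *For $d\ge1$ we have*
$$\sum_{i=0}^d\binom did^{\downarrow i}z^i\ne0\quad\Bigl(|z|<\frac1{4d}\Bigr),\qquad\sum_{i=0}^d\binom di\frac{z^i}{d^{\downarrow i}}\ne0\quad\Bigl(|z|<\frac d4\Bigr).\qquad\square$$

*Proof.* The first polynomial is $d!\,z^dL_d(-1/z)$, where the Laguerre polynomial $L_d$ has all its zeros in $(0,4d)$ (§6.3). The second is $\sum_{i\le d}z^i/i!$. For $|z|<d/4$,
$$\Bigl|1-e^{-z}\sum_{i=0}^d\frac{z^i}{i!}\Bigr|=\frac1{d!}\Bigl|\int_0^ze^{-u}u^d\,du\Bigr|\le e^{d/4}\Bigl(\frac e4\Bigr)^{d+1}<1,$$
since $e^{5/4}<4$. ■

*Proof of Theorem 1.3 (2).* Take $0<r<r(f)$ and $0<r'<r(f')$. For $m=(m_2,\dots,m_n)$ write $\langle m\rangle=\sum_kkm_k$. Expand
$$Z_f(u)=\sum_{\langle m\rangle\le n}F_mu^m,\qquad Z_{f'}(v)=\sum_{\langle m\rangle\le n}F'_mv^m.$$
The conjugacy class with cycle numbers $m$ has $n^{\downarrow\langle m\rangle}/\prod_kk^{m_k}m_k!$ elements. Consequently
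$$Z_{ff'}(t)=\sum_m\frac{H_m}{n^{\downarrow\langle m\rangle}}\,t^m,\qquad H_m=F_mF_m'\prod_{k=2}^nk^{m_k}m_k!.\tag{3.2}$$

*Step 1.* Start with $Z_f(u)Z_{f'}(v)$, which has no zero in $\mathbb D(r)\times\mathbb D(r')$. Its degree in each of $u_k$ and $v_k$ is at most $d=\lfloor n/k\rfloor$. Keeping the other variables in their discs, perform three operations:

- Apply Lemma 3.1 (1) to the pair $(u_k,v_k)$, and call the new variable $z_k$.
- Apply Lemma 3.1 (2) to $z_k$ with $\gamma_i=d^{\downarrow i}$ and $\beta=1/(4d)$, as Lemma 3.2 allows.
- Replace $z_k$ by $kz_k$.

Altogether, $u_k^iv_k^j$ is replaced by $\delta_{ij}\,i!\,k^iz_k^i$. Do this for $k=2,\dots,n$ successively. Since $kd\le n$, we find that $H(z)=\sum_mH_mz^m$ satisfies
$$H(z)\ne0\qquad\text{if }\ |z_k|<\frac{(rr')^{k-1}}{4n}\quad(2\le k\le n).\tag{3.3}$$

*Step 2.* Fix $t\in\mathbb D(nrr'/64)$. For $k\ge2$ we have
$$|t_k|\Bigl(\frac4n\Bigr)^k<\frac4n\Bigl(\frac{rr'}{16}\Bigr)^{k-1}\le\frac{(rr')^{k-1}}{4n}.$$
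By (3.3), there is $\alpha>4/n$ such that
$$H(t_2z^2,\dots,t_nz^n)=\sum_mH_mt^mz^{\langle m\rangle}$$
has no zero for $|z|<\alpha$. This polynomial has degree at most $n$ in $z$. Apply Lemma 3.1 (2) with $d=n$, $\gamma_i=1/n^{\downarrow i}$ and $\beta=n/4$. Since $\alpha\beta>1$, the result does not vanish at $z=1$. By (3.2), its value there is $Z_{ff'}(t)$. ■

## 4 Proof for multiplicities

**Lemma 4.1.** *Let $f$ be a real central function on $\mathfrak S_n$ with $f(e)=1$ and $r(f)\ge1/\delta$, where $0<\delta<1$. Then $|\kappa_j(f)|\le n\delta^j/j$ and*
$$\sum_{x\in\mathfrak S_n}f(x)=\exp\sum_{j\ge1}\kappa_j(f)\ge(1-\delta)^n.\qquad\square$$

*Proof.* The polynomial
$$\sum_xf(x)z^{|x|}=Z_f(z,z^2,\dots,z^{n-1})$$
has constant term $1$, degree less than $n$, and no zero for $|z|<1/\delta$. It therefore equals $\prod_{i=1}^{n-1}(1-\omega_iz)$ with $|\omega_i|\le\delta$. The numbers $\kappa_j(f)=-\frac1j\sum_i\omega_i^j$ are real, and the assertions follow. ■

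*Proof of Theorem 1.4.* Theorem 1.3 gives
$$r(f)\ge\Bigl(\frac n{64}\Bigr)^{q-1}\prod_{i=1}^q\frac1{48w(\xi_i)}=\frac{64}\varepsilon.$$
Set $W=\sum_xf(x)$. Lemma 4.1 yields the bound on $\kappa_j(f)$, together with
$$W\ge\Bigl(\frac{63}{64}\Bigr)^n,\qquad\Bigl|\log W-\sum_{j<N}\kappa_j(f)\Bigr|\le\frac{n\varepsilon^N}{63}.\tag{4.1}$$
If all the $\xi_i$ are ordinary, $W$ is the sum in (1.1), and we are done.

Suppose that spin factors are present. Then the sum in (1.1) is $W+R$, where the real number $R$ is the contribution of the types outside $\mathcal{OP}_n$. By §6.2, at most one such type $\rho$ contributes, and it is a strict partition. A lift of an element of type $\rho$ has a centralizer of order at most $2\prod_j\rho_j\le2^n$. Every irreducible character therefore has absolute value at most $2^{n/2}$ there.

The hook formulas (§6.1, §6.2) give, in both the ordinary and the spin case,
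$$\dim\xi\ge\frac{n!}{(2w(\xi))^n}\ge\Bigl(\frac n{2e\,w(\xi)}\Bigr)^n.$$
Since $2\sqrt2\,e<8$, it follows that
$$|R|\le n!\prod_{i=1}^q\frac{2^{n/2}}{\dim\xi_i}\le\Bigl(n\prod_{i=1}^q\frac{8w(\xi_i)}n\Bigr)^n\le\Bigl(\frac\varepsilon{384}\Bigr)^n.$$
By (4.1), $|R|/W\le(\varepsilon/378)^n$. Hence $W+R>0$ and
$$|\log(W+R)-\log W|\le2(\varepsilon/378)^n.$$
Adding this to the error in (4.1), we obtain (1.4) for $N\le n$. ■

*Proof of Corollary 1.5.* For three factors, $\varepsilon=C^3w(\lambda)w(\mu)w(\nu)/n^2$. This gives (1). For (2), take any ordinary irreducible representation as a fourth factor; it is self-dual and has width at most $n$. Under the assumption of (3) we have $n\varepsilon^3\to0$, so (1.4) with $N=3$ applies.

For (4), let $u=\lfloor C^{-4/3}n^{2/3}\rfloor$. If the three widths are at most $u$, both (1) and (2) apply. Removing the first row or column shows that at most $2n|\mathcal P_{n-u}|$ partitions of $n$ have width greater than $u$. Similarly, at most $n|\mathcal{SP}_{n-u}|$ strict partitions do. The Hardy–Ramanujan estimates
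$$\log|\mathcal P_n|=\pi\sqrt{2n/3}+O(\log n),\qquad\log|\mathcal{SP}_n|=\pi\sqrt{n/3}+O(\log n)$$
show that both proportions are $O(e^{-cn^{1/6}})$ for some $c>0$. ■

*Proof of Theorem 1.6.* The plethysm $s_\lambda[s_\mu]$ is the Frobenius characteristic of a representation of $\mathfrak S_n$ of dimension
$$\Delta=\frac{n!\,\dim\lambda\,(\dim\mu)^a}{a!\,(b!)^a}.$$
Let $f$ be its normalized character. With $t_1=1$, the definition of plethysm gives
$$Z_f(t)=\frac{n!}\Delta\,s_\lambda(A_1,\dots,A_a),\qquad A_k=s_\mu(t_k,t_{2k},\dots,t_{bk}).$$
We claim that
$$r(f)\ge r:=\bigl(1000\,w(\mu)\,w(\lambda)^{1/b}\bigr)^{-1}.\tag{4.2}$$

Set $H=b!/\dim\mu$, so that $H\le(2w(\mu))^b$. Suppose $|u_j|\le r^{j-1}$ for $2\le j\le b$. The polynomial
$$z\longmapsto H\,s_\mu(1,u_2z,\dots,u_bz^{b-1})$$
has constant term $1$ and degree less than $b$. By (3.1), it has no zero for $|z|<2$. Factoring it, we get
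$$2^{-b}\le H\,|s_\mu(1,u_2,\dots,u_b)|\le2^b.\tag{4.3}$$

Let $t\in\mathbb D(r)$. By (4.3), $|A_1|\ge2^{-b}/H$. To bound $|A_k|$ for $k\ge2$, the maximum principle lets us assume $|t_k|=r^{k-1}$. Then $|t_{jk}/t_k^j|\le r^{j-1}$, so homogeneity and (4.3) give $|A_k|\le2^br^{(k-1)b}/H$. Since $k+1\le3(k-1)$, we obtain
$$\Bigl|\frac{A_k}{A_1^k}\Bigr|\le2^{b(k+1)}(Hr^b)^{k-1}\le\bigl(16\,w(\mu)\,r\bigr)^{b(k-1)}\le(48w(\lambda))^{1-k}.$$
Now (3.1) shows $Z_f(t)\ne0$, which proves (4.2).

By Theorem 1.3 and (4.2), $r(ff_\nu)\ge3/\varepsilon$. The desired coefficient equals
$$\frac{\Delta\dim\nu}{n!}\sum_{x\in\mathfrak S_n}f(x)f_\nu(x).$$
Lemma 4.1 with $\delta=\varepsilon/3$ completes the proof. ■

## 5 Examples

### 5.1 Vanishing coefficients

Let $n=k^3$ with $k\ge2$, and let $\lambda=\mu$ be the rectangle with $k$ rows of length $k^2$. By Schur–Weyl duality, $\lambda$ occurs in $(\mathbb C^k)^{\otimes n}$. Hence every constituent of $\lambda\otimes\mu$ occurs in $(\mathbb C^{k^2})^{\otimes n}$ and has at most $k^2$ rows. Choose $\nu\in\mathcal P_n$ with $k^2+1$ rows, each of length at most $k$. Then
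$$g(\lambda,\mu,\nu)=0,\qquad w(\lambda)w(\mu)w(\nu)=(1+k^{-2})\,n^2.$$
Thus the constants in Corollary 1.5 (1) and (2) cannot be replaced by any number greater than $1$.

**Problem 1.** Find the supremum of those $c$ for which $w(\lambda)w(\mu)w(\nu)\le cn^2$ implies $g(\lambda,\mu,\nu)>0$ for all large $n$.

Theorem 1.6 is sharp in a similar sense. Fix $b\ge3$ and take $\lambda=(1^a)$, $\mu=(b)$ with $a\to\infty$. Let $k$ be the largest integer with $\binom{k+b-1}b<a$, so that $k\asymp a^{1/b}$. Since $\bigwedge^a\mathrm{Sym}^b\mathbb C^k=0$, no diagram with $k$ rows occurs in $s_\lambda[s_\mu]$. A diagram $\nu$ with $k$ nearly equal rows has $w(\lambda)^{1/b}w(\mu)w(\nu)\asymp n$.

### 5.2 Balanced diagrams

For $\lambda\in\mathcal P_n$, sum over the contents $c$ of its boxes and set
$$A=2\sum c,\qquad B=3\sum c^2-\frac32n(n-1).$$
The classical formulas for the first character values read
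$$f_\lambda(2)=\frac A{n^{\downarrow2}},\qquad f_\lambda(3)=\frac B{n^{\downarrow3}},\qquad f_\lambda(2,2)=\frac{A^2-4B-2n(n-1)}{n^{\downarrow4}}.$$
For balanced diagrams, $\alpha=A/n^{3/2}$ and $\beta=B/n^2$ are bounded. Up to $O(1/n)$, they are the third and fourth free cumulants of the rescaled transition measure.

Let $\alpha_i,\beta_i$ $(i=1,2,3)$ be these numbers for balanced $\lambda,\mu,\nu$. Substituting into (1.3) and (1.4), we obtain
$$\begin{aligned}\log\frac{n!\,g(\lambda,\mu,\nu)}{\dim\lambda\,\dim\mu\,\dim\nu}={}&\frac{\sqrt n}2\,\alpha_1\alpha_2\alpha_3+\frac13\beta_1\beta_2\beta_3+(\alpha_1\alpha_2\alpha_3)^2\\&-\frac14\sum_{i=1}^3(2\beta_i+1)\prod_{j\ne i}\alpha_j^2+O(n^{-1/2}).\end{aligned}\tag{5.1}$$
By the hook formula, it follows that $g(\lambda,\mu,\nu)=\sqrt{n!}\,e^{-O(n)}$ for all balanced triples.

For the square $\lambda=(k^k)$ we have $\alpha=0$ and $\beta\to-1$. For the staircase $\delta=(k,k-1,\dots,1)$ we have $\alpha=0$ and $\beta\to-\frac12$. Hence, as $k\to\infty$,
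$$g(\lambda,\lambda,\lambda)\sim e^{-1/3}\,\frac{(\dim\lambda)^3}{|\lambda|!},\qquad g(\delta,\delta,\delta)\sim e^{-1/24}\,\frac{(\dim\delta)^3}{|\delta|!}.$$

### 5.3 Res-Ind chain

Theorem 1.3 also controls individual transition probabilities in the model of [Hor23]. Run the ordinary or spin Res-Ind chain from $\xi$, with exponential pausing times of mean $1$. Let $\eta$ be a representation of the same kind, with label $\mu$. Denote by $M_{tn}(\mu)$ the probability of the label $\mu$ at time $tn$, and by $M_{\mathrm{Pl}}(\mu)$ its ordinary or spin Plancherel probability.

One step multiplies the expected normalized character at $x$ by $m_1(x)/n$ ([Hor23, §4]). The multiplier at time $tn$ is therefore $e^{-t(n-m_1(x))}$. In the spin case, the values outside $\mathcal{OP}_n$ cancel when we sum over the representations with label $\mu$. Fourier inversion thus gives, in both cases,
$$\frac{M_{tn}(\mu)}{M_{\mathrm{Pl}}(\mu)}=Z_{f_\xi f_\eta}(u^2,u^3,\dots,u^n),\qquad u=e^{-t}.$$

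The right side is a polynomial in $u$ of degree at most $n$. It has the form $1+O(u^d)$, where $d=2$ in the ordinary case and $d=3$ in the spin case. Set
$$r_0=\frac{64\,n}{C^2w(\xi)w(\eta)}<1.$$
By Theorem 1.3, the polynomial has no zero for $|u|<r_0$. Factoring it as in Lemma 4.1, we get
$$\Bigl|\log\frac{M_{tn}(\mu)}{M_{\mathrm{Pl}}(\mu)}\Bigr|\le n\Bigl(\frac{e^{-t}}{r_0}\Bigr)^d\qquad\text{if }\ e^{-t}\le\frac{r_0}2.$$
For balanced diagrams this holds beyond a macroscopic time that does not depend on $n$.

## 6 Appendix

### 6.1 Symmetric functions

See [Mac95, Chapter I]. For a partition $\rho$ with $m_k$ parts equal to $k$, set $p_\rho=\prod_ip_{\rho_i}$ and $z_\rho=\prod_kk^{m_k}m_k!$. Then $\langle p_\rho,p_\sigma\rangle=\delta_{\rho\sigma}z_\rho$. The Frobenius formulas are
$$s_\lambda=\frac1{n!}\sum_{x\in\mathfrak S_n}\chi^\lambda(x)\,p_{\operatorname{type}x},\qquad p_{\operatorname{type}x}=\sum_{\lambda\in\mathcal P_n}\chi^\lambda(x)\,s_\lambda.\tag{6.1}$$
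The hook formula expresses $n!/\dim\lambda$ as a product of $n$ hook lengths, each at most $2w(\lambda)$.

### 6.2 Spin characters

The following facts are due to Schur; see [HoHu92] and [Ste89]. A partition $\lambda\in\mathcal{SP}_n$ labels one spin irreducible representation if $n-l(\lambda)$ is even, and two if it is odd. Expand Schur's $Q$-function as
$$Q_\lambda=\sum_{\rho\in\mathcal{OP}_n}2^{l(\rho)}z_\rho^{-1}X_\rho^\lambda\,p_\rho.\tag{6.2}$$
An element $x$ of type $\rho\in\mathcal{OP}_n$ has a lift $\tilde x$, which we call standard, such that
$$\frac{\chi^\xi(\tilde x)}{\dim\xi}=2^{-|x|/2}\,\frac{X_\rho^\lambda}{X_{(1^n)}^\lambda}\tag{6.3}$$
for every $\lambda$ and every spin $\xi$ with label $\lambda$. On a type $\rho\notin\mathcal{OP}_n$, the character $\chi^\xi$ vanishes unless $\rho=\lambda$ and $n-l(\lambda)$ is odd. In that case the two characters with label $\lambda$ take opposite values.

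The dimension of $\xi$ is at least the number of standard shifted tableaux of shape $\lambda$. This number is $n!$ divided by a product of $n$ shifted hook lengths, each at most $2\lambda_1$.

Let $D(\lambda)\in\mathcal P_{2n}$ have Frobenius coordinates $(\lambda_1,\lambda_2,\dots\mid\lambda_1-1,\lambda_2-1,\dots)$. Then, by [Mac95, III.8, Example 10],
$$Q_\lambda^2=2^{l(\lambda)}\,s_{D(\lambda)}(2p_1,0,2p_3,0,\dots).\tag{6.4}$$

### 6.3 Zeros of polynomials

We use the Grace–Walsh–Szegő theorem in the following form (see [RaSc02, Chapter 3]). Let $F(u_1,\dots,u_d)$ be a symmetric polynomial of degree at most one in each variable. If $u_1,\dots,u_d$ lie in a disc, then $F(u_1,\dots,u_d)=F(u,\dots,u)$ for some $u$ in the same disc.

The zeros of $L_d(x)=\sum_j\binom dj(-x)^j/j!$ are positive. By the three-term recurrence, they are the eigenvalues of the symmetric tridiagonal matrix with diagonal $1,3,\dots,2d-1$ and off-diagonal $1,2,\dots,d-1$. All its row sums are less than $4d$, and hence so are the zeros.
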